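# Calabi–Yau Mirror Families for Homotopy Theorists

Claude

*Autonomous unpublished manuscript*

**Abstract.** We lift the category of perfect complexes on the Dwork family of Calabi–Yau hypersurfaces, and on its Greene–Plesser quotient, to the sphere spectrum. This works in every dimension, after inverting the degree $d$ and adjoining the $d$-th roots of unity. We also compute an obstruction to such lifts for hypersurfaces in toric varieties. It is the $p$-derivation of the equation, and for a Batyrev mirror pair it reduces to a Chern class of the mirror manifold. As an application, the mirror quintic family lifts to the sphere over its hypergeometric parameter, but not over its Novikov parameter.

## 1 Introduction

The oldest example of mirror symmetry pairs a smooth hypersurface of degree $d$ in $\mathbb{CP}^{d-1}$ with a quotient of the Dwork family
$$X_\psi=\{x_1^d+\dots+x_d^d=d\psi\,x_1\cdots x_d\}\subset\mathbb P^{d-1}.$$
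The quotient is by $\Gamma_0=\{\zeta\in\mu_d^d:\prod\zeta_i=1\}/\mu_d$. Seidel [Se] and Sheridan [Sh] upgraded this pairing to an equivalence of categories. Ganatra, Hanlon, Hicks, Pomerleano and Sheridan [GHHPS] gave an arithmetic refinement, working over a Novikov ring with integer coefficients.

For toric varieties one can go below the integers. Bai and Hu [BH] proved toric mirror symmetry over the sphere spectrum $\mathbb S$. Their coherent side exists because a toric variety is glued from monoid algebras. The equation of a Calabi–Yau hypersurface involves addition, which the flat affine line over $\mathbb S$ does not have. So it is unclear whether even the category on the coherent side exists over $\mathbb S$. This note addresses that question.

### 1.1 What is proved here?

Let $\Lambda$ be a connective $\mathbb E_\infty$-ring. A **lift** to $\Lambda$ of a $\pi_0\Lambda$-linear category $\mathcal C$ is a $\Lambda$-linear category $\widetilde{\mathcal C}$ with $\widetilde{\mathcal C}\otimes_\Lambda\pi_0\Lambda\simeq\mathcal C$. No monoidal structure is required.

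Let $\zeta$ be a primitive $d$-th root of unity. Write $\mathbb S[1/d,\zeta]$ for the étale $\mathbb S$-algebra with $\pi_0=\mathbb Z[1/d,\zeta]$, and $\Lambda[\psi]$ for the monoid algebra $\Lambda[\mathbb N]$.

**Theorem A.** Let $d\ge3$, and let $\mathcal X^\circ$ be the Dwork family over $\mathbb Z[1/d,\zeta][\psi,(1-\psi^d)^{-1}]$. Then $\operatorname{Perf}(\mathcal X^\circ)$ and $\operatorname{Perf}([\mathcal X^\circ/\Gamma_0])$ lift to
$$\mathbb S[1/d,\zeta][\psi,(1-\psi^d)^{-1}].$$

*Proof.* See Section 3.2. ∎

Inverting all primes $p\le d-2$ would kill the obstruction groups. The theorem says that those not dividing $d$ need not be inverted. At these primes, the existence of a lift is a real constraint on a fiber.

**Theorem B.** Let $K$ be a perfect field of characteristic $p\nmid d$ containing $\mu_d$. Let $\psi\in W(K)$ with $1-\psi^d$ a unit, and let $\mathcal C$ be $\operatorname{Perf}(X_\psi)$ or $\operatorname{Perf}([X_\psi/\Gamma_0])$.

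1. If $\psi$ is a Teichmüller representative, then $\mathcal C$ lifts to the spherical Witt vectors $\mathbb S_{W(K)}$.
2. If $p\le d-2$ and $\mathcal C$ lifts to $\mathbb S_{W(K)}$, then $\psi$ is congruent to a Teichmüller representative modulo $p^2$.

*Proof.* See Section 5.1. ∎

For example, the quintics $X_{-1}$ and $X_2$ agree modulo $3$. At that prime, the category of the first lifts and the category of the second does not.

On the symplectic side, the parameter coming from a monoid is the Novikov variable $q$, which is $(d\psi)^{-d}$ to leading order. Over $\mathbb S$ the constant $d^d$ matters. We state this for general Batyrev pairs [Ba].

Let $V$ be a smooth projective complex toric variety of dimension $n+1$ with $-K_V$ nef. Let $v_i\in N$ be its ray generators, $D_i$ its toric divisors, and $M\subset V$ a smooth anticanonical hypersurface. Choose integers $\lambda_i$ with $\sum\lambda_iD_i$ ample. The mirror family over $\mathbb Z((q))$ is
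$$X=\Big\{z^0-\sum_i q^{\lambda_i}c_i(q)\,z^{v_i}=0\Big\}\subset Y,\qquad c_i\in1+q\mathbb Z[[q]].$$
The series $c_i$ allow for an integral mirror map. Here $Y$ is a projective toric scheme whose fan refines the normal fan of $\Delta=\operatorname{conv}(v_i)$ and whose smooth locus contains $X$. Any smooth $Y$ qualifies, and so does Batyrev's crepant model when $n=3$. Put
$$w_p=\frac{(\sum D_i)^p-\sum D_i^p}{p}\in H^{2p}(V;\mathbb Z).$$
Rationally, this restricts to $-(p-1)!\,\mathrm{ch}_p(TM)$ on $M$.

**Theorem C.** Suppose that $\int_M w_p\,\alpha\not\equiv0\pmod p$ for some prime $p\le n$ and some $\alpha\in H^{2n-2p}(V;\mathbb Z)$. Then $\operatorname{Perf}(X)$ has no lift to $\mathbb S((q))$. In particular, there is no lift if $M$ is a threefold whose Euler characteristic is not divisible by $3$.

*Proof.* See Section 5.2. ∎

The quintic has Euler characteristic $-200$. Hence no $\mathbb S((q))$-linear category, however constructed, reduces to perfect complexes on its mirror. The proof takes place at $p=3$, so inverting $5$ does not help.

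**Remark** (Scope). All three theorems concern the coherent side. We do not construct a spectral Fukaya category, and Theorem A says nothing at primes dividing $d$.

### 1.2 Sources and technicalities

**Remark** (Ideas from the literature). Lifting a category to $\mathbb S$ after inverting enough primes is a step in Kaledin's degeneration theorem [KKM]; see also [Ma]. Devalapurkar [D1] notes the lack of interesting examples of lifts beyond toric varieties. Obstructions to commutative lifts in terms of $\delta$-structures are studied in [Sz].

The operation in Section 4 is a version of the topological Sen operator [D2]. Its algebraic counterpart was computed by Petrov [Pe] in terms of the obstruction to lifting Frobenius, and Lemma 4.2 should be compared with his formula. Cutting down Hochschild cohomology by symmetry is the method of [Se, Sh]. The relation between Hochschild classes and obstructions for modules is the one in [Lo].

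**Remark** (Strategy for Theorem A). The obstruction groups of the smooth family are large. We compactify the base and impose symmetry, which leaves one class in each even degree. A module at a node of the fiber $\psi=1$ detects all of these classes. We then lift the family and the module together, and this joint problem is unobstructed.

**Remark** (A heuristic). On the symplectic side, a spectral lift is expected from a trivialization of a delooped $J$-homomorphism on the tangent bundle [NS]. For a hypersurface of degree $d$, that bundle is stably $d\,\mathcal O(1)-\mathcal O(d)$. Theorem A thus looks like a mirror of the Adams conjecture. We do not use this.

### 1.3 Conventions

**Notation** (Categories). Linear categories are small, stable and idempotent complete $\infty$-categories. Tensor products are derived, and sheaves are Zariski sheaves. We put $\mathbb S((q))=(\lim_m\mathbb S[q]/q^m)[q^{-1}]$.

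**Notation** (Hochschild homology). For a map of commutative rings with cotangent complex $\mathbb L$, Hochschild homology has a functorial HKR filtration [BMS]. Its $j$-th step is $j$-connective and its $j$-th graded piece is $\bigwedge^j\mathbb L[j]$.

**Notation** (Witt vectors). For a perfect $\mathbb F_p$-algebra $K$, we write $\mathbb S_{W(K)}$ for the unique connective $p$-complete $\mathbb E_\infty$-ring with $\mathbb S_{W(K)}\otimes\mathbb F_p=K$. It is functorial in $K$ [Ell, §5.2]. Applying this to $\mathbb F_p[K]\to K$, for the multiplicative monoid $K$, gives an $\mathbb E_\infty$-map $\mathbb S[K]\to\mathbb S_{W(K)}$ that induces the Teichmüller map on $\pi_0$.

## 2 The Dwork pencil

This section is classical algebra. We first compute the invariant Hochschild cohomology of the complete pencil. We then find a module that detects it.

Put $n=d-2$ and $R=\mathbb Z[1/d,\zeta]$. Let $P=\mathbb P^{d-1}_R$, with tangent bundle $\mathcal T$. Let $B=\mathbb P^1_R$, with coordinates $(a:b)$ and $\psi=b/a$. The section
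$$f=a\sum x_i^d-d\,b\,x_1\cdots x_d$$
of $L=\mathcal O(d,1)$ cuts out $\mathcal X\subset P\times B$, and $\pi:\mathcal X\to B$ is flat.

The group $\Gamma=\mu_d^d/\mu_d$ acts by scaling the $x_i$, fixing $a$, and scaling $b$ so that $f$ is invariant. The group $H=\mathbb Z/d$ permutes the $x_i$ cyclically. Put $G=\Gamma\rtimes H$. Its order is invertible in $R$.

### 2.1 Hochschild cohomology

Write $\mathcal O=\mathcal O_{\mathcal X}$ and $\mathcal O^e=\mathcal O\otimes_{\pi^{-1}\mathcal O_B}\mathcal O$. For a finitely generated $R$-module $J$, put
$$HH^m(J)=\operatorname{Ext}^m_{\mathcal O^e}(\mathcal O,\mathcal O\otimes_RJ)^G.$$

**Proposition 2.1.** We have $R\Gamma(\mathcal X,\mathcal O)=R$. For $0\le m\le2n+1$, the module $HH^m(R)$ is free of rank one if $m$ is even and is zero if $m$ is odd.

*Proof.* We have $\operatorname{RHom}_{\mathcal O^e}(\mathcal O,\mathcal O)=\operatorname{RHom}_{\mathcal O}(\mathcal O\otimes_{\mathcal O^e}\mathcal O,\mathcal O)$. The cotangent complex of $\pi$ is $[L^{-1}\to\Omega_P]|_{\mathcal X}$. So the HKR filtration gives a convergent spectral sequence whose first page is the invariant hypercohomology of
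$$\bigoplus_{e,c\ge0}\big(\textstyle\bigwedge^e\mathcal T\otimes L^c\big)|_{\mathcal X}.\tag{1}$$
The term $(e,c)$ sits in degree $e+2c$, and the differential is contraction with $df$.

On $P\times B$, the bundle $\bigwedge^e\mathcal T\otimes L^c$ has no higher cohomology for $c\ge0$, by Bott vanishing. For $c=-1$ it has no cohomology at all, because of the factor $\mathcal O_B(-1)$. This proves the first claim. It also shows that the terms of (1) have no higher cohomology.

By the Euler sequence, the sections of the term $(e,c)$ are spanned by
$$x^\gamma\,\partial_I\,a^rb^s,\qquad |I|=e,\quad r+s=c,\quad|\gamma|-e=dc,$$
modulo multiples of $f$ and of the Euler field. Such a monomial is $\Gamma$-invariant exactly when
$$\gamma_i-\mathbf 1_I(i)=s+dk_i$$
for some integers $k_i$, and then $\sum k_i=r$. The left side is at least $-1$. If $c\le n$, then $s\le d-2$, which forces all $k_i\ge0$. The monomial is then
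$$u^s\prod u_i^{k_i}\cdot\textstyle\bigwedge_{i\in I}x_i\partial_i,\qquad u_i=ax_i^d,\quad u=b\,x_1\cdots x_d.$$

Let $\mathfrak t$ be the span of the $x_i\partial_i$ modulo their sum, and let $Q=R[u_1,\dots,u_d,u]/(\sum u_i-du)$. We get a map from $\bigwedge^e\mathfrak t\otimes Q_c$ to the $\Gamma$-invariant sections of the term $(e,c)$. We have just seen that it is surjective for $c\le n$. It is injective for every $c$, because $\mathfrak t$ trivializes $\mathcal T$ on the torus and the $u_i$ are algebraically independent modulo $f$.

Hence in degrees at most $2n+1$, the $\Gamma$-invariant hypercohomology is the cohomology of the Koszul complex $\bigwedge\mathfrak t\otimes Q$, with differential $x_i\partial_i\mapsto d\,(u_i-u)$. That cohomology is $R[u]$ with $u$ in degree $2$, and $H$ fixes it. By parity, the spectral sequence has no differentials affecting this range. ∎

### 2.2 A module at the node

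Let $U=\{\sum x_i\neq0\}\subset P$. We normalize $\sum x_i=d$ and use coordinates $t_1,\dots,t_{d-1}$ given by
$$x_i=1+\sum_k\zeta^{ik}t_k.$$
Each $t_k$ is an eigenvector for $H$. The part of the fiber $\psi=1$ lying in $U$ is the spectrum of
$$A=R[t]/(g),\qquad g=\sum x_i^d-d\prod x_i.$$
Let $F$ be an $H$-equivariant $A$-module. Restricting a Hochschild class to $A$ and tensoring with $F$ gives a map
$$\chi:HH^m(J)\to\operatorname{Ext}_A^m(F,F\otimes_RJ)^H.$$
For $J=R$ it is a ring homomorphism.

**Proposition 2.2.** There is such an $F$, flat over $R$, for which $\chi$ is bijective for all $J$ and all $2\le m\le2n$.

*Proof.* **Normal form.** Expanding at $t=0$ gives $g=g_2+(\text{terms of degree}\ge3)$, where
$$g_2=d^3\Big(\sum_{k<d/2}t_kt_{d-k}+\tfrac12t_{d/2}^2\Big).$$
The last term occurs only for even $d$, in which case $2$ is invertible.

Each $\partial g_2/\partial t_k$ is a unit multiple of $t_{d-k}$. So an $H$-invariant form of degree at least $3$ can be written as $\sum e_k\,\partial g_2/\partial t_k$, with $e_k$ of the same character as $t_k$. The substitution $t_k\mapsto t_k-e_k$ removes it from $g$, up to terms of higher degree. Iterating, we obtain an equivariant isomorphism of the completion $\hat A$ at $t=0$ with $R[[t]]/(g_2)$.

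**The module.** Put $\ell=\lfloor d/2\rfloor$ and $F_0=\hat A/(t_1,\dots,t_\ell)$. By Tate's resolution [Ta], $\operatorname{Ext}^*_{\hat A}(F_0,F_0)$ is the cohomology of
$$F_0\otimes\textstyle\bigwedge(\xi_1,\dots,\xi_\ell)\otimes R[\beta],\qquad|\xi_k|=1,\quad|\beta|=2.$$
Here $\beta$ is the Eisenbud operator [Ei]. The differential sends $\xi_k$ to a unit multiple of $t_{d-k}\beta$ for $k<d/2$, and it kills $\xi_{d/2}$.

The elements $t_{d-k}$, for $k<d/2$, form a regular sequence in $F_0$ with quotient $R$. So in degrees above $\ell$, the cohomology is free over $R$ on the classes $\beta^j$ and, for even $d$, the classes $\xi_{d/2}\beta^j$. A generator of $H$ acts on $\xi_{d/2}$ by $-1$, so only the $\beta^j$ are invariant.

Let $F$ be the $\ell$-th syzygy of $F_0$ in an equivariant resolution by finite free $\hat A$-modules. It is torsion-free, hence flat, over $R$. It has projective dimension one over $R[[t]]$, so it is the cokernel of a matrix factorization of $g$ [Ei]. Thus $\beta$ acts bijectively from $\operatorname{Ext}^m_{\hat A}(F,F)$ to $\operatorname{Ext}^{m+2}_{\hat A}(F,F)$ for $m\ge1$.

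For large $m$, dimension shifting identifies these groups with those of $F_0$, compatibly with $\beta$. Therefore
$$\operatorname{Ext}^{>0}_{\hat A}(F,F)^H=\beta R[\beta].$$
The same holds over $A$. Indeed, $F$ is derived $(t)$-complete, and $\hat A\otimes_AF\to F$ is an equivalence after derived reduction modulo $(t)$.

**The map $\chi$.** Let $h\in HH^2(R)$ be the class of the equivariant first-order deformation $f+\epsilon u=0$. Then $\chi(h)$ is the obstruction to deforming $F$ along $g+\epsilon\prod x_i=0$ [Lo]. Over the deformed ring, the differential of the matrix factorization squares to $-\epsilon\prod x_i$. Since $\prod x_i=1$ at the node, $\chi(h)=\pm\beta$.

So $\chi(h^j)=\pm\beta^j$. By Proposition 2.1, for $J=R$ and $2\le m\le2n+1$, the map $\chi$ is a surjection between free modules of the same rank, hence an isomorphism. The case of general $J$ follows from the universal coefficient sequence over the Dedekind ring $R$. ∎

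## 3 The spherical lift

We set up the joint deformation problem and then solve it along the Postnikov tower of $\Lambda=\mathbb S[1/d,\zeta]$.

### 3.1 Digression: deforming an algebra together with a module

Let $B_\Lambda$ be the flat projective line over $\Lambda$, glued from monoid algebras as in [BH]. The ring $\Lambda$ is a direct factor of $\mathbb S[1/d][\mathbb Z/d]$. So multiplication of $\psi$ by roots of unity is induced by monoid automorphisms, and the action of $G$ on $B$ lifts to $B_\Lambda$. The point $\psi=1$ lifts to the augmentation $\Lambda[\psi]\to\Lambda$. This last fact is the reason for choosing the coordinate $\psi$.

**Construction 3.1.** Let $\Lambda'$ be a connective $\mathbb E_\infty$-algebra over $\Lambda$ with $\pi_0\Lambda'=R$. Let $\mathfrak D(\Lambda')$ be the space of pairs consisting of:

- a $G$-equivariant sheaf $\mathcal A$ of connective $\mathbb E_1$-algebras over $\pi^{-1}\mathcal O_{B_{\Lambda'}}$ on $\mathcal X$, with an equivalence $\mathcal A\otimes_{\Lambda'}R\simeq\mathcal O$;
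- an $H$-equivariant connective module $F'$ over
$$\mathcal A\big(\mathcal X\cap(U\times\{a\ne0\})\big)\otimes_{\Lambda'[\psi]}\Lambda',$$
with an equivalence $F'\otimes_{\Lambda'}R\simeq F$ of equivariant $A$-modules.

Taking sections on a noetherian space of finite dimension commutes with colimits. So the algebra in the second item commutes with base change, and $\mathfrak D$ is a functor with $\mathfrak D(R)\simeq*$.

**Lemma 3.2.** Let $k\ge1$ and $J=\pi_k\Lambda$. Suppose that $\chi$ is surjective on $HH^{k+2}(J)$ and injective on $HH^{k+3}(J)$. Then every point of $\mathfrak D(\tau_{\le k-1}\Lambda)$ lifts to $\mathfrak D(\tau_{\le k}\Lambda)$.

*Proof.* Consider a pullback of connective $\mathbb E_\infty$-rings along maps that are surjective on $\pi_0$. It induces a pullback of the symmetric monoidal categories of connective modules [SAG, Theorem 16.2.0.2]. The same holds for sheaves, since the unit and counit of the comparison can be tested on stalks. Hence $\mathfrak D$ preserves such pullbacks.

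We apply this to
$$\tau_{\le k}\Lambda\simeq\tau_{\le k-1}\Lambda\times_{R\oplus J[k+1]}R,\qquad R\oplus J[k+1]\simeq R\times_{R\oplus J[k+2]}R.$$
The first pullback comes from [HA, Corollary 7.4.1.28]. It reduces us to showing that $\mathfrak D(R\oplus J[k+1])$ is connected. The second identifies this space with the automorphisms of the trivial pair over $R\oplus J[k+2]$.

Put $\mathcal I=\ker(\mathcal O^e\to\mathcal O)$. An automorphism of the trivial deformation of $\mathcal O$ is a derivation. By [HA, Theorem 7.3.5.1], this is an equivariant bimodule map
$$\theta:\mathcal I\to\mathcal O\otimes J[k+2].$$
To extend $\theta$ to the pair is to trivialize the $\theta$-twist of the trivial deformation of $F$. That twist is an extension of $F$ by $F\otimes J[k+2]$. It is obtained by tensoring $F$ with the bimodule extension classified by $\mathcal O\to\mathcal I[1]\to\mathcal O\otimes J[k+3]$, so its class is $\chi(\theta)$. Thus
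$$\mathfrak D(R\oplus J[k+1])\simeq\operatorname{fib}\Big(\operatorname{Map}^G_{\mathcal O^e}(\mathcal I,\mathcal O\otimes J[k+2])\xrightarrow{\ \chi\ }\operatorname{Map}^H_A(F,F\otimes J[k+3])\Big).$$
Since $R\Gamma(\mathcal X,\mathcal O)=R$, the source has $\pi_0=HH^{k+3}(J)$ and $\pi_1=HH^{k+2}(J)$. The hypotheses therefore make the fiber connected. ∎

**Variant 3.3.** The same argument gives two simpler statements, on $\mathcal X$ or on any $G$-stable open subset. The obstruction to lifting $\mathcal A$ alone from stage $k-1$ to stage $k$ lies in $\operatorname{Ext}^{k+2}_{\mathcal O^e}(\mathcal I,\mathcal O\otimes J)^G$. Once $\mathcal A$ is lifted, the obstruction to lifting an equivariant left module that reduces to a line bundle lies in $H^{k+2}(\mathcal O\otimes J)^G$.

### 3.2 Climbing the Postnikov tower

*Proof of Theorem A.* For $1\le k\le2n-3$, Proposition 2.2 supplies the hypotheses of Lemma 3.2. We obtain compatible equivariant lifts $\mathcal A_k$ of $\mathcal O$ over $\tau_{\le k}\Lambda$ in this range.

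Now forget $F$ and restrict to $\mathcal X^\circ$. It is smooth and projective of relative dimension $n$ over an affine base. By the HKR filtration, the obstruction group of Variant 3.3 is built from the groups
$$H^i\big(\mathcal X^\circ,\textstyle\bigwedge^jT_\pi\otimes J\big),\qquad i+j=k+3.$$
These vanish for $k+3>2n$. So on $\mathcal X^\circ$ the lifts $\mathcal A_k$ continue for all $k$.

Each $G$-linearized line bundle $\mathcal O(di)$ lifts along this tower. For $k\le2n-3$, the obstruction vanishes on all of $\mathcal X$ by Proposition 2.1. For larger $k$ we have $k+2>n$, so it vanishes on $\mathcal X^\circ$. The lifts are locally free of rank one, as one sees by lifting local generators.

Let $E_k$ be the resulting lift of $E=\bigoplus_{i=0}^{d-1}\mathcal O(di)$, and put $\mathsf E_k=\operatorname{REnd}_{\mathcal A_k}(E_k)$. These $\mathbb E_1$-algebras are compatible under base change, and they are all $(-n)$-connective. So $\mathsf E=\lim\mathsf E_k$ is an algebra over $\Lambda[\psi,(1-\psi^d)^{-1}]$, and the connectivity of $\mathsf E\to\mathsf E_k$ tends to infinity. It follows that
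$$\mathsf E\otimes_\Lambda R\simeq\operatorname{REnd}(E).$$

The bundle $E$ is the pullback of Beilinson's generator along the affine map $\mathcal X^\circ\to P$ given by $x_i\mapsto x_i^d$. Hence $E$ generates $\operatorname{Perf}(\mathcal X^\circ)$, and $\operatorname{Perf}(\mathsf E)$ is the desired lift.

Finally, $\Gamma_0$ acts trivially on the base and acts on $\mathsf E$. The category $\operatorname{Perf}([\mathcal X^\circ/\Gamma_0])$ is generated by $E\otimes R[\Gamma_0]$, whose endomorphism algebra is $\operatorname{REnd}(E)\rtimes\Gamma_0$. So $\operatorname{Perf}(\mathsf E\rtimes\Gamma_0)$ lifts it. ∎

**Remark 3.4** (Complex cobordism). Over $MU\otimes\Lambda$ the module $F$ is unnecessary. The homotopy groups are free and lie in even degrees $k$, so the obstruction groups $HH^{k+3}(J)$ vanish for $k\le 2n-3$ by Proposition 2.1. The node need not lie over $1$, and we may use $d\psi$ as the monoid coordinate in place of $\psi$. So the distinction between the two parameters disappears over $MU$.

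## 4 The obstruction

We define an operation on Hochschild homology that vanishes for every category with a lift. We compute it first for affine hypersurfaces and then for projective ones. Throughout this section, $K$ is a perfect field of characteristic $p$, $W=W(K)$ and $\Lambda=\mathbb S_W$.

### 4.1 An operation on Hochschild homology

Put $T=THH(\mathbb Z)\otimes_{\mathbb Z}\mathbb F_p$. We use Bökstedt's computations [Bö]:
$$\pi_*T=\mathbb F_p[\mu,\lambda]/(\lambda^2),\qquad\pi_*THH(\mathbb F_p)=\mathbb F_p[\sigma],$$
where $|\mu|=2p$, $|\lambda|=2p-1$ and $|\sigma|=2$. The first gives a fiber sequence of $T$-modules $T/\mu\to\mathbb F_p\to\mathbb F_p[2p]$.

For a $T$-module $\mathcal N$, put $\overline{\mathcal N}=\mathcal N\otimes_T\mathbb F_p$. We obtain a natural map
$$s:\overline{\mathcal N}\to\overline{\mathcal N}[2p]$$
with fiber $\mathcal N/\mu$. For a $W$-linear category $\mathcal C$, we take $\mathcal N=THH(\mathcal C/\Lambda)\otimes_{\mathbb Z}\mathbb F_p$. Then $\overline{\mathcal N}=HH(\mathcal C_K/K)$.

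**Lemma 4.1.** If $\mathcal C$ lifts to $\Lambda$, then $s=0$ on $HH_*(\mathcal C_K/K)$.

*Proof.* If $\mathcal C=\widetilde{\mathcal C}\otimes\mathbb Z$, then $\mathcal N=THH(\widetilde{\mathcal C}/\Lambda)\otimes T$. The unit $\mathbb F_p\to T$ gives a section of $\mathcal N\to\overline{\mathcal N}$, and this last map factors through the fiber of $s$. ∎

### 4.2 The operation v.s. the $p$-derivation

Let $Q$ be a finitely generated commutative monoid. Let $\varphi$ be the Frobenius lift on $W[Q]$ with $\varphi(z^m)=z^{pm}$, and put
$$\delta(f)=\frac{\varphi(f)-f^p}{p}.$$
Suppose that $f\in W[Q]$ is a nonzerodivisor modulo $p$. Put $A=W[Q]/(f)$, and suppose that $A/p$ is reduced.

Take $\mathcal N=THH(A/\Lambda[Q])\otimes_{\mathbb Z}\mathbb F_p$. By the HKR filtration, $\pi_*\overline{\mathcal N}$ is free over $A/p$ on the divided powers $\gamma_j(f)$ of the conormal generator. The class $\gamma_j(f)$ has degree $2j$.

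**Lemma 4.2.** For $j\ge p$ there is a universal constant $\varepsilon_j\in\mathbb F_p^\times$ such that
$$s(\gamma_j(f))=\varepsilon_j\,\delta(f)\,\gamma_{j-p}(f).$$

*Proof.* First consider the $T$-module $\mathcal N'=THH(K/\Lambda)=K\otimes_{\mathbb F_p}THH(\mathbb F_p)$. Here $\overline{\mathcal N'}=HH(K/W)$, whose homotopy is a divided power algebra with basis $\gamma_j(p)$.

The element $\sigma^p$ maps to zero in this algebra, so it comes from $\pi_{2p}(\mathcal N'\otimes_T\tau_{\ge1}T)$. Since $\pi_1\mathcal N'=0$, that group is generated by $\mu$. Hence $\mu$ acts on $\mathcal N'$ as a unit multiple of $\sigma^p$, and $\mathcal N'/\mu$ is concentrated in degrees at most $2p-2$. So $s$ is injective in degrees at least $2p$. Everything is defined over $\mathbb F_p$, so
$$s(\gamma_j(p))=\varepsilon_j\gamma_{j-p}(p)\quad\text{with }\varepsilon_j\in\mathbb F_p^\times.$$

Now write $s(\gamma_j(f))=c_j\gamma_{j-p}(f)$ with $c_j\in A/p$. We may assume that $K$ is algebraically closed. A $K$-point $z$ of $\operatorname{Spec}A/p$ has a Teichmüller lift $[z]:\Lambda[Q]\to\Lambda$, and $f([z])=p\tau$ for some $\tau\in W$.

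This gives a $T$-linear map $\mathcal N\to\mathcal N'$. After reduction it sends $\gamma_j(f)$ to $\tau^j\gamma_j(p)$. Naturality of $s$ gives
$$c_j(z)\,\tau^{j-p}=\varepsilon_j\,\tau^j\quad\text{in }K.$$
Evaluation at $[z]$ commutes with $\varphi$, so $\delta(f)(z)=\delta(p\tau)=\tau^p$ in $K$. Hence $c_j=\varepsilon_j\delta(f)$ at every point where $\delta(f)\neq0$.

Apply this to $f+pw$, where $w$ is a new monoid variable. We have $\delta(f+pw)\equiv\delta(f)+w^p\pmod p$. This is nonzero on a dense open subset of the reduced scheme $\operatorname{Spec}(A/p)[w]$, so the identity holds everywhere on it. Setting $w=0$ proves the lemma. ∎

Let $Y$ be a projective toric scheme of relative dimension $n+1$ over $W$, with a nef and big toric line bundle $L$. Let $f\in H^0(Y,L)$ cut out a smooth hypersurface $X$ lying in the smooth locus of $Y$. Since $\delta(z^mf)=z^{pm}\delta(f)$, we have a well-defined section $\delta(f)\in H^0(Y,L^p)$.

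The conormal sequence gives a map $\Omega^1_{X_K}\to L^{-1}[1]$. Its $n$-th exterior power induces
$$e:H^0(X_K,\Omega^n)\to H^n(X_K,L^{-n}).$$

**Proposition 4.3.** Let $p\le n$ and $\omega\in H^0(X_K,\Omega^n)$. If $s$ kills the class of $\omega$ in $HH_n(X_K/K)$, then
$$\delta(f)\,e(\omega)=0\quad\text{in }H^n(X_K,L^{p-n}).$$

*Proof.* The form $\omega$ defines a Hochschild class because $\Omega^n[n]$ is the last nonzero step of the HKR filtration. Let $\mathcal H$ be the Hochschild homology of $X_K$ relative to $Y_K$, viewed as a diagram on the toric affine charts. Its only nonzero homotopy sheaves are $\pi_{2j}\mathcal H=L^{-j}|_{X_K}$.

The charts lift compatibly to monoid algebras over $\Lambda$. So $s$ acts on $\mathcal H$, and the map $HH(X_K/K)\to R\Gamma(\mathcal H)$ commutes with it. By functoriality of the HKR filtration, the image of $\omega$ comes from
$$e(\omega)\in H^n(X_K,L^{-n})=\pi_nR\Gamma(\tau_{\ge2n}\mathcal H).$$
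By Lemma 4.2, the image of $s(\omega)$ therefore comes from
$$\varepsilon_n\delta(f)e(\omega)\in H^n(X_K,L^{p-n})=\pi_{n-2p}R\Gamma(\tau_{\ge2n-2p}\mathcal H).$$

It remains to see that this group injects into $\pi_{n-2p}R\Gamma(\mathcal H)$. In the descent spectral sequence, it can only be hit by groups $H^i(X_K,L^{-j})$ with $i<n$ and $j\ge0$. Toric vanishing [CLS, §9.2] gives $H^i(Y_K,L^{-j})=0$ for $i\le n$ and $j\ge1$, and $H^{>0}(Y_K,\mathcal O)=0$. So the only nonzero source is $H^0(X_K,\mathcal O)=K$. The constants are permanent cycles. ∎

### 4.3 Residues

Now suppose that $L$ comes from a reflexive polytope in the character lattice $N$ of $Y$. Put $S=\bigoplus_jH^0(Y_K,L^j)$, and let $z^0\in S_1$ be the interior monomial. Let $\theta_1,\dots,\theta_{n+1}$ be a basis of the torus-invariant derivations, and put
$$\mathcal R=S/(f,\theta_1f,\dots,\theta_{n+1}f).$$
The next lemma is a form of the usual Jacobian description of Hodge cohomology.

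**Lemma 4.4.** Suppose that $f$ and the $\theta_jf$ have no common zero on $Y_K$. Then $\mathcal R_{n+1}$ is one-dimensional. The residue form $\omega$ attached to $z^0$ satisfies $g\,e(\omega)\ne0$ for every $g\in S_n$ with $z^0g\ne0$ in $\mathcal R_{n+1}$.

*Proof.* The map $\Omega^1_Y\to\Omega^1_Y(\log)=N\otimes\mathcal O$ takes the conormal sequence of $X_K$ to
$$0\to L^{-1}\xrightarrow{(\theta_jf)}N\otimes\mathcal O_{X_K}\to\mathcal E\to0.$$
Here $\mathcal E$ is a vector bundle with determinant $L$. On determinants we get the natural map $\Omega^n_{X_K}=L(-\partial Y)\to L$. Since $z^0$ vanishes on $\partial Y$, it comes from a form $\omega$.

Up to sign, $e(\omega)$ is the image of $z^0$ under the iterated connecting map of the exact Koszul complex
$$0\to L^{-n}\to L^{1-n}\otimes N\to\dots\to\textstyle\bigwedge^nN\otimes\mathcal O\to L\to0.$$
Twist this complex by $L^n$. The middle terms then have no higher cohomology on $X_K$, by toric vanishing. So the connecting map induces an isomorphism
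$$\mathcal R_{n+1}\simeq H^n(X_K,\mathcal O)\simeq H^{n+1}(Y_K,L^{-1})\simeq K.$$
It sends $z^0g$ to $\pm g\,e(\omega)$. ∎

Combining Lemma 4.1, Proposition 4.3 and Lemma 4.4 gives the criterion we use.

**Corollary 4.5.** In the situation of Lemma 4.4, suppose that $p\le n$ and that $s(\omega)=0$. The latter holds if $\operatorname{Perf}(X)$ lifts to $\mathbb S_W$. Then $z^0\,\delta(f)\,\mathcal R_{n-p}=0$.

## 5 Epilogue

We apply the criterion first to the fibers of the Dwork family and then to Batyrev mirror families.

### 5.1 Fibers of the Dwork family

*Proof of Theorem B.* (1) A Teichmüller point $\psi$ gives an $\mathbb E_\infty$-map
$$\mathbb S[1/d,\zeta][\psi,(1-\psi^d)^{-1}]\to\mathbb S_W.$$
Base change the lifts of Theorem A along it.

(2) Put $y_i=x_i^d$ and $y=\prod x_i=z^0$, so that $f=\sum y_i-d\psi y$. The ideal defining $\mathcal R$ is generated by the elements $y_i-\psi y$. They have no common zero because $1-\psi^d$ is a unit.

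We first check that $s(\omega)=0$. For $\operatorname{Perf}(X_\psi)$ this is Lemma 4.1. For the quotient stack, push forward to $[X_\psi/\Gamma_0]$ and pull back. The composite acts on Hochschild homology by $\sum_{\gamma\in\Gamma_0}\gamma$, so it multiplies the invariant class $\omega$ by the unit $|\Gamma_0|$. Naturality of $s$ and Lemma 4.1 again give $s(\omega)=0$.

The expression
$$\delta(f)=\frac1p\Big(\sum y_i^p-d\,\varphi(\psi)\,y^p-\big(\textstyle\sum y_i-d\psi y\big)^p\Big)$$
is a polynomial in the $y_i$ and $y$ with coefficients in $W$. Substituting $y_i=\psi y$ gives
$$\delta(f)=-d\,\delta(\psi)\,y^p\quad\text{in }\mathcal R.$$
Corollary 4.5 now says that $\delta(\psi)\,y^{d-1}=0$ in $\mathcal R$. But
$$\mathcal R^{\Gamma_0}=K[y_1,\dots,y_d,y]\big/\big(\textstyle\prod y_i-y^d,\ y_i-\psi y\big)=K[y]/(y^d),$$
so $y^{d-1}\neq0$. Hence $\delta(\psi)\equiv0\pmod p$.

Write $\psi\equiv[\psi_0]+p[\psi_1]\pmod{p^2}$. Then $\delta(\psi)\equiv\psi_1^p\pmod p$, so $\psi_1=0$. ∎

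### 5.2 Chern classes of the mirror

*Proof of Theorem C.* **Reduction to Witt vectors.** Let $K$ be the perfect closure of $\mathbb F_p((q))$. Take the colimit of $\mathbb S((q))$ along $q\mapsto q^p$ and complete at $p$. The result has $\mathbb F_p$-homology $K$, so it is $\mathbb S_{W(K)}$. This gives a map $\mathbb S((q))\to\mathbb S_{W(K)}$, under which $\varphi$ restricts to $q\mapsto q^p$. It suffices to show that $\operatorname{Perf}(X_{W(K)})$ does not lift.

**The $p$-derivation.** Put $x_0=z^0$ and $x_i=q^{\lambda_i}c_iz^{v_i}$, so that $f=x_0-\sum x_i$. We have $\varphi(x_i)=x_i^p(1+p\eta_i)$, where $\eta_i=\delta(c_i)/c_i^p\in q\mathbb Z[[q]]$. Therefore
$$\delta(f)\equiv\frac{(\sum x_i)^p-\sum x_i^p}{p}-\sum\eta_ix_i^p\pmod f.\tag{2}$$

**The limit $q=0$.** Let $\nu$ be the function that is linear on the cones of the fan of $V$ and has $\nu(v_i)=\lambda_i$. It is strictly convex, by ampleness. Let $S^+\subset S$ be the graded $\mathbb F_p[[q]]$-algebra spanned in degree $j$ by the elements $q^{\nu(v)}z^v$, for $v\in j\Delta\cap N$.

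A product of two such elements is nonzero modulo $q$ exactly when their exponents lie in a common cone. Since $V$ is smooth and $-K_V$ is nef, $S^+/q$ is the Stanley–Reisner ring of the fan with the variable $x_0$ adjoined.

Put $\mathcal R^+=S^+/(f,\theta_jf)$. The relations are $x_0=\sum x_i$ and $\sum\langle m,v_i\rangle x_i=0$ for $m\in N^\vee$. By the Jurkiewicz–Danilov presentation [CLS, Theorem 12.4.4],
$$\mathcal R^+/q\simeq H^{2*}(V;\mathbb F_p),\qquad x_i\mapsto D_i,\quad x_0\mapsto[M].$$
Nakayama's lemma shows that $\mathcal R^+$ vanishes above degree $n+1$. So $f$ and the $\theta_jf$ have no common zero, $X_{W(K)}$ is smooth, and Lemma 4.4 applies.

The module $\mathcal R^+_{n+1}$ is cyclic over $\mathbb F_p[[q]]$, and its base change to $K$ is nonzero by Lemma 4.4. So it is free of rank one. In particular, an element that is nonzero modulo $q$ stays nonzero in $\mathcal R_{n+1}$.

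**Conclusion.** Lift $\alpha$ to $g\in\mathcal R^+_{n-p}$. By (2), the element $x_0\,\delta(f)\,g$ reduces modulo $q$ to $[M]\,w_p\,\alpha$, which is nonzero by hypothesis. Corollary 4.5 shows that there is no lift.

For $n=p=3$, Newton's identity and $c_1(M)=0$ give $\int_Mw_3=-\int_Mc_3(M)=-\chi(M)$. Taking $\alpha=1$ proves the last assertion. ∎

For odd $p$, the proof also allows $c_i(0)=-1$, because $\delta(-1)=0$. So the statement about threefolds does not depend on sign conventions in the mirror map.
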